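\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\def\RP{\mathbb{RP}}
\def\CP{\mathbb{CP}}
\def\M{{\bf M}}
\def\F{{\bf F}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}

\title{Topology and the multiplicities of the volume spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study when two terms of the volume spectrum of a closed Riemannian manifold can be equal. We prove that this never happens on an oriented four-manifold of nonzero signature: the widths of every metric are strictly increasing. The same is true in dimensions four and six if a twisted signature is nonzero. On the other hand, every open book carries a metric whose first two widths coincide. This determines which simply connected manifolds of dimension at most seven have a metric with a multiple width, up to homeomorphism in dimension four.

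We also prove that $\RP^3$, $\CP^3$ and $\RP^7$ have their first $\dim+1$ widths equal, as round spheres do. This answers a question of Martins in the negative.
\end{abstract}

\maketitle

\section{Introduction}

We consider the problem of deciding which closed manifolds carry a Riemannian metric for which two min-max values of the area functional coincide.

The volume spectrum of a closed connected Riemannian manifold $(M^{n+1},g)$ is the nondecreasing sequence of widths
$$
\omega_p(M,g)=\inf_{\Phi\in\mathcal P_p}\ \sup_x\ \M(\Phi(x)),\qquad p\geq1,
$$
where $\mathcal P_p$ is the set of $p$-sweepouts of $M$ by modulo two hypersurfaces. It goes back to Gromov \cite{gromov} and Guth \cite{guth}, and it shares several features with the spectrum of the Laplacian, including a Weyl law \cite{lmn}. We say that $g$ has a \emph{multiple width} if $\omega_p=\omega_{p+1}$ for some $p$. Otherwise we call its volume spectrum \emph{simple}.

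For the Laplacian the influence of topology on multiplicities is a two-dimensional phenomenon. Cheng \cite{cheng} bounded the multiplicities on a surface in terms of the genus. Colin de Verdi\`ere \cite{cdv} showed that on any closed manifold of dimension at least three the first eigenvalue can have any multiplicity.

Multiple widths occur on round spheres, where $\omega_1=\dots=\omega_{n+2}$, on the round projective plane \cite{amn}, and on flat two-tori \cite{sun}. In dimensions three to seven, Marques and Neves \cite{mn-ricci} proved that a multiple width forces infinitely many minimal hypersurfaces, and Aiex \cite{aiex} refined this with Lusternik--Schnirelmann category. Ambrozio, Marques and Neves \cite{amn} showed that a surface with $\omega_1=\omega_3$ is a sphere or a projective plane, and Martins \cite{martins} that $\omega_1=\omega_4$ characterizes the round projective plane. To our knowledge, no manifold of dimension at least three was known on which every metric has simple volume spectrum.

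We prove that such manifolds exist. Let $M$ be closed and oriented of dimension $2k$. Let $E$ be a flat real vector bundle over $M$ with a parallel nondegenerate bilinear form, symmetric if $k$ is even and skew-symmetric if $k$ is odd. The intersection form on $H_k(M;E)$ is then symmetric and nondegenerate. Its signature $\sigma(M,E)$ is called a twisted signature of $M$. For $k$ even and $E=\mathbb R$ it is the usual signature $\sigma(M)$.

\begin{thmA}
Let $M$ be a closed, connected, oriented manifold of dimension four or six with a nonzero twisted signature. Then every smooth Riemannian metric $g$ on $M$ satisfies
$$
\omega_1(M,g)<\omega_2(M,g)<\omega_3(M,g)<\cdots.
$$
In particular this holds on any four-manifold with $\sigma(M)\neq0$.
\end{thmA}

There is no assumption of genericity or on the curvature. The theorem applies to $\CP^2$ and to the K3 surface. A closed oriented surface $S$ of genus $\gamma\geq2$ has a twisted signature equal to $\pm4(\gamma-1)$, and twisted signatures are multiplicative (Meyer \cite{meyer}). So it also applies to $S\times\CP^2$ and to products of two or three such surfaces.

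The signature is known to obstruct the existence of open book decompositions (Winkelnkemper \cite{winkelnkemper}, Quinn \cite{quinn}; see also Neumann \cite{neumann} for twisted signatures). Our second result is a converse to Theorem A in these terms.

\begin{thmB}
Let $M$ be a closed connected manifold of dimension at least three that has an open book decomposition. Then there is a smooth metric $g$ on $M$ with $\omega_1(M,g)=\omega_2(M,g)$.
\end{thmB}

The two theorems combine as follows.

\begin{cor}
Let $M$ be a closed, connected, orientable manifold of dimension at least three.
\begin{itemize}
\item[(i)] If $\dim M$ is odd, or if $M$ is simply connected and $\dim M=6$, then $M$ has a metric with a multiple width.
\item[(ii)] If $M$ is simply connected and $\dim M=4$, then $M$ is homeomorphic to a smooth manifold that has a metric with a multiple width if and only if $\sigma(M)=0$.
\end{itemize}
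\end{cor}

One can also ask for which manifolds the first width can have a multiplicity as large as on the round sphere. Martins \cite{martins} pointed out that, for $n+1\geq3$, the sphere was the only closed manifold known to have a metric with $\omega_1=\omega_{n+2}$, and suggested that there might be no other. We show that there are others, one of them simply connected.

\begin{thmC}
For the metrics induced by the unit spheres $S^3$ and $S^7$,
\begin{align*}
\omega_1(\RP^3)=\dots=\omega_4(\RP^3)&=\pi^2,\\
\omega_1(\CP^3)=\dots=\omega_7(\CP^3)&=\pi^3/4,\\
\omega_1(\RP^7)=\dots=\omega_8(\RP^7)&=\pi^4/4.
\end{align*}
\end{thmC}

Low widths of $\RP^3$ were studied earlier by Batista and Lima \cite{bl}. The point of Theorem C is the number of equal widths, and not the value of the first one.

\subsection{Main ideas and plan of the paper}
Suppose that $\omega_p=\omega_{p+1}$. Lusternik--Schnirelmann theory predicts a loop of minimal hypersurfaces of area $\omega_p$ along which the two sides are exchanged. If this loop were an isotopy, the two sides would carry the same classes in middle-dimensional homology. These classes would form a Lagrangian subspace, and the signature would vanish.

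For an arbitrary metric the loop need not be an isotopy. The hypersurfaces can be disconnected, sheets can merge, necks can pinch, and the limit varifolds can have multiplicity. We attach to each side a subspace of $H_k(M;E)$, and we show that it does not change under any of these degenerations (Proposition \ref{constant}). If the signature is nonzero, the subspaces of the two sides are different (Lemma \ref{lagrangian}). This selects one side of every cycle close to a min-max varifold, which is incompatible with $\omega_p=\omega_{p+1}$.

For Theorem B we choose a metric in which all pages are minimal and have area $\pi$. Pairs of pages give $\omega_2\leq2\pi$. For the lower bound we symmetrize a region of $M$, page by page, into a region of the round two-sphere. For Theorem C we use tubes around projective subspaces of middle dimension, parametrized by a Grassmannian.

Section 2 contains the results from min-max theory that we need. Section 3 studies the homology of the sides of a minimal hypersurface. Theorem A is proved in Section 4, Theorem B and the Corollary in Section 5, and Theorem C in Section 6.

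\section{Preliminaries}

Let $(M^{n+1},g)$ be closed and connected. We write $\mathcal C$ for the space of sets of finite perimeter with the distance ${\rm vol}(U\triangle U')$, and $\mathcal Z$ for the space of their modulo two boundaries. The map $\partial:\mathcal C\to\mathcal Z$ is a double cover for the flat topology, and its deck transformation is $U\mapsto M\setminus U$ (\cite{mn-morse}, Section 5). Let $\overline\lambda\in H^1(\mathcal Z;\mathbb Z_2)$ be its characteristic class. The varifold of $T\in\mathcal Z$ is $|T|$. The symbol $\F$ denotes both the varifold distance and the distance $\mathcal F(S,T)+\F(|S|,|T|)$ on $\mathcal Z$.

A $p$-sweepout is an $\F$-continuous map $\Phi:X\to\mathcal Z$, defined on a finite complex, with $\Phi^*\overline\lambda^p\neq0$. Maps that are continuous in the flat topology and have no concentration of mass give the same widths (\cite{lmn}, Corollary 2.13).

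A one-sweepout contains a loop that lifts to a path from a set to its complement. Therefore, if $\mathcal I:\mathcal C\to\mathbb R$ is continuous and $\mathcal I(M\setminus U)=-\mathcal I(U)$, then
\begin{equation}\label{odd}
\omega_1(M,g)\geq\inf\{\M(\partial U):\mathcal I(U)=0\}.
\end{equation}

A sequence $\Phi_i:X_i\to\mathcal Z$ of $p$-sweepouts is \emph{optimal} if $\sup\M(\Phi_i)\to\omega_p$. Its \emph{critical set} consists of the varifolds of mass $\omega_p$ that are subsequential limits of $|\Phi_i(x_i)|$, with $x_i\in X_i$. We call the sequence \emph{$m$-tight} if every element of the critical set is stationary and each $X_i$ is a subcomplex of a standard cubical subdivision of $[0,1]^m$.

An \emph{$L$-admissible family} is a family of concentric geodesic annuli $\{s_i<d(x,\cdot)<r_i\}$, $1\leq i\leq L$, with $r_1<{\rm inj}(M)/4$ and $4r_{i+1}<s_i$. For $n\geq2$ these annuli are simply connected, so properly embedded hypersurfaces in them are two-sided. For $\omega>0$, let $\mathcal V(\omega,L)$ be the set of stationary integral varifolds $V$ of mass $\omega$ such that
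\begin{itemize}
\item $\spt V$ is a smooth, closed, embedded minimal hypersurface, possibly disconnected or one-sided;
\item $\spt V$ is stable in at least one annulus of every $L$-admissible family.
\end{itemize}

We use the Almgren--Pitts theory in the following form.

\begin{thm}\label{minmax}
Suppose $3\leq n+1\leq7$.
\begin{itemize}
\item[(a)] For every $p$ there are $m\in\mathbb N$ and an $m$-tight optimal sequence of $p$-sweepouts.
\item[(b)] For every $m$ there is $L\in\mathbb N$ such that the critical set of any $m$-tight optimal sequence of $p$-sweepouts meets $\mathcal V(\omega_p,L)$.
\end{itemize}
\end{thm}

Part (a) is the reduction of the dimension of the domain (\cite{imn}, Proposition 2.2, and \cite{li}, Proposition 3.2), followed by pull-tight. Part (b) is what the combinatorial argument of Pitts proves (\cite{pitts}, 4.9--4.10; see \cite{mn-morse}, Section 4, and \cite{li}). If every critical varifold fails to be almost minimizing in all the annuli of some $L$-admissible family, that argument gives homotopic sweepouts with masses uniformly below $\omega_p$. So some critical varifold is almost minimizing, and hence stable, in one annulus of each family. It is then almost minimizing in all small annuli around each point, and it is regular by \cite{pitts}, \cite{ss} (see \cite{mn-ricci} for modulo two coefficients).

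The next proposition is a standard variant of Sharp's compactness theorem \cite{sharp}; compare \cite{li}. We include the proof.

\begin{prop}\label{compact}
Suppose $4\leq n+1\leq7$. Any sequence $\{V_j\}\subset\mathcal V(\omega,L)$ has a subsequence that converges to some $V\in\mathcal V(\omega,L)$. Moreover $\spt V_j\to\spt V$ in the Hausdorff distance, and the convergence is smooth and locally graphical, with finitely many sheets, outside a finite set $\mathcal S\subset\spt V$.
\end{prop}

\begin{proof}
After passing to a subsequence, $V_j$ converges to a stationary integral varifold $V$ of mass $\omega$. By the monotonicity formula, $\Sigma_j=\spt V_j$ converges to $\Sigma=\spt V$ in the Hausdorff distance.

Fix a countable basis of the topology of $M$ made of small balls. By a diagonal argument we can assume that in each of these balls $\Sigma_j$ is either stable for all large $j$ or unstable for all large $j$. Let $\mathcal S\subset\Sigma$ be the set of points that lie only in balls of the second kind. If $\mathcal S$ had an accumulation point, we could center there an $L$-admissible family of annuli, each containing a ball of the second kind. This contradicts $V_j\in\mathcal V(\omega,L)$, so $\mathcal S$ is finite. The curvature estimates of Schoen and Simon \cite{ss} give smooth graphical convergence outside $\mathcal S$.

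If $\Sigma\setminus\mathcal S$ is unstable in an annulus, so is $\Sigma_j$ for large $j$. Hence $\Sigma\setminus\mathcal S$ is stable in one annulus of every $L$-admissible family. It follows that $\Sigma$ is stable in a punctured ball around each $x\in\mathcal S$, since otherwise we could choose inductively $L$ admissible annuli centered at $x$ in which it is unstable. The regularity theorem of \cite{ss} shows that $\Sigma$ is smooth and embedded at $x$. Points have zero capacity in $\Sigma$, and so $V\in\mathcal V(\omega,L)$.
\end{proof}

\section{The homology of the sides of a minimal hypersurface}

In this section $M$ is oriented, $n+1=2k$ with $k\in\{2,3\}$, and $E$ is a flat bundle as in the Introduction. For $X\subset M$ we denote by $[X]$ the image of $H_k(X;E)$ in $H_k(M;E)$. Orthogonality refers to the intersection form. We will use that a finite covering is surjective on homology with coefficients in a flat real vector bundle, by the transfer.

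Let $\Sigma\subset M$ be a closed embedded hypersurface. A \emph{side} of $\Sigma$ is any union $\Omega$ of components of $M\setminus\Sigma$, possibly empty. The opposite side is $\Omega'=M\setminus(\Sigma\cup\Omega)$. We do not require $\partial\Omega=\Sigma$, because the flat limit of a sequence of cycles can be smaller than the support of its varifold limit. Define
$$
A(\Omega,\Sigma)=[\Omega]+[\Sigma]\subset H_k(M;E).
$$

\begin{lem}\label{lagrangian}
If $\sigma(M,E)\neq0$, then $A(\Omega,\Sigma)\neq A(\Omega',\Sigma)$.
\end{lem}

\begin{proof}
Let $W=[M\setminus\Sigma]=[\Omega]+[\Omega']$. The boundary of a tubular neighborhood of $\Sigma$ is a double cover of $\Sigma$, so $[\Sigma]\subset W$. In the exact sequence
$$
H_k(M\setminus\Sigma;E)\to H_k(M;E)\to H_k(M,M\setminus\Sigma;E)\cong H^k(\Sigma;E),
$$
the second map is given by intersecting with cycles of $\Sigma$. Hence $W=[\Sigma]^\perp$, and $W^\perp=[\Sigma]\subset W$.

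The subspaces $[\Omega]$ and $[\Omega']$ are orthogonal since the two sets are disjoint, and $[\Sigma]$ is orthogonal to $W$. So $A(\Omega,\Sigma)$ and $A(\Omega',\Sigma)$ are orthogonal, and their sum is $W$. If they were equal, we would have $W\subset W^\perp$ and therefore $W=W^\perp$. A nondegenerate symmetric form with such a subspace has signature zero.
\end{proof}

Let $\mathcal Q(\omega,L)$ be the set of pairs $(\Omega,V)$ with $V\in\mathcal V(\omega,L)$ and $\Omega$ a side of $\spt V$. On pairs formed by a set of finite perimeter and a varifold we use the distance
$$
d\big((U_1,V_1),(U_2,V_2)\big)={\rm vol}(U_1\triangle U_2)+\F(V_1,V_2).
$$
We record the following fact.
\begin{itemize}
\item[($*$)] Suppose that $U_j\in\mathcal C$, that $\|\partial U_j\|\leq\|V_j\|$ as measures, and that $V_j\to V\in\mathcal V(\omega,L)$. Then a subsequence of $U_j$ converges to a side of $\spt V$.
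\end{itemize}
Indeed, a subsequence converges to some $U\in\mathcal C$, and $\|\partial U\|\leq\|V\|$ by lower semicontinuity. So the characteristic function of $U$ is constant on each component of $M\setminus\spt V$. By ($*$) and Proposition \ref{compact}, the space $\mathcal Q(\omega,L)$ is compact.

\begin{prop}\label{constant}
The map $(\Omega,V)\mapsto A(\Omega,\spt V)$ is locally constant on $\mathcal Q(\omega,L)$.
\end{prop}

\begin{proof}
Let $(\Omega_j,V_j)\to(\Omega,V)$, and write $\Sigma_j=\spt V_j$ and $\Sigma=\spt V$. It is enough to prove that $A(\Omega_j,\Sigma_j)=A(\Omega,\Sigma)$ along a subsequence. So we can assume the convergence of Proposition \ref{compact}, with exceptional set $\mathcal S$.

Let $\Pi:N\to\Sigma$ be a closed tubular neighborhood, which is a bundle of intervals. Choose disjoint closed $n$-disks $D_x\subset\Sigma$ centered at the points $x\in\mathcal S$, and put
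$$
C=\bigcup_{x\in\mathcal S}\Pi^{-1}(D_x),\qquad \Sigma^\circ=\Sigma\setminus\bigcup_{x\in\mathcal S}\Int D_x.
$$
Each component of $C$ is a closed $(n+1)$-ball. For large $j$ we have $\Sigma_j\subset\Int N$, the hypersurface $\Sigma_j$ is transverse to the fibers over $\Sigma^\circ$, and
\begin{equation}\label{cover}
\Pi:\Sigma_j\setminus\Int C\to\Sigma^\circ
\end{equation}
is a surjective finite covering. We fix such a $j$.

\medskip
{\bf Claim:} If $X$ is one of $\Sigma$, $\Sigma_j$, $\Omega_j$, then $[X]=[X\setminus\Int C]$.
\medskip

The set $\Sigma_j\cap\partial C$ is a disjoint union of graphs over the spheres $\partial D_x$. Hence every component of $X\cap\partial C$ is an $(n-1)$-sphere, the product of an $(n-1)$-sphere and an interval, or an $n$-disk. The bundle $E$ is trivial over $C$, and $1\leq k-1\leq n-2$. Therefore $H_{k-1}(X\cap\partial C;E)=0$.

By transversality we can apply the Mayer--Vietoris sequence to $X\cap C$ and $X\setminus\Int C$. It shows that $H_k(X;E)$ is generated by the homology of these two sets. Since $[X\cap C]\subset[C]=0$, the claim follows.

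\medskip
The claim, and the transfer applied to \eqref{cover}, give
$$
[\Sigma_j]=[\Sigma_j\setminus\Int C]=[\Sigma^\circ]=[\Sigma].
$$

Next we consider $\Omega_j$. The set $M\setminus(\Sigma_j\cup\Int C)$ is the disjoint union of two relatively open parts. The first consists of $M\setminus\Int N$ together with, in each fiber over $\Sigma^\circ$, the two segments that go from an endpoint of the fiber to the nearest point of $\Sigma_j$. It deformation retracts along the fibers onto $M\setminus\Int N$. The second part lies between sheets of $\Sigma_j$, and so it is contained in $N$. The set $\Omega_j\setminus\Int C$ is a union of components of these two parts. Since $[N]=[\Sigma]$, the claim gives
$$
[\Omega_j]+[\Sigma]=[\Omega_j\setminus\Int N]+[\Sigma].
$$

Each component of $M\setminus\Int N$ is either contained in $\Omega_j$ or disjoint from it. As $\Omega_j\to\Omega$, we have $\Omega_j\setminus\Int N=\Omega\setminus\Int N$ for large $j$. This set is a deformation retract of $\Omega$. We conclude that $[\Omega_j]+[\Sigma_j]=[\Omega]+[\Sigma]$.
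\end{proof}

\section{Simplicity of the volume spectrum}

We now prove Theorem A. The splitting of the domain of a sweepout that we use is the Lusternik--Schnirelmann argument of \cite{mn-ricci}, in the form given in \cite{amn}.

\begin{proof}[Proof of Theorem A]
Suppose that $\sigma(M,E)\neq0$ and that $\omega_p=\omega_{p+1}=\omega$. By Theorem \ref{minmax}(a) there is an $m$-tight optimal sequence $\Phi_i:X_i\to\mathcal Z$ of $(p+1)$-sweepouts. Let $L$ be given by Theorem \ref{minmax}(b), and let $\mathcal Q=\mathcal Q(\omega,L)$.

Fix a total order on the set of subspaces of $H_k(M;E)$. For $(\Omega,V)\in\mathcal Q$, put $s(\Omega,V)=1$ if $A(\Omega,\spt V)$ precedes $A(\Omega',\spt V)$, and $s(\Omega,V)=-1$ otherwise. Lemma \ref{lagrangian} gives
$$
s(\Omega',V)=-s(\Omega,V).
$$
By Proposition \ref{constant} the function $s$ is locally constant. Since $\mathcal Q$ is compact, there is $\delta>0$ such that $s$ takes the same value at any two points at distance less than $2\delta$.

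For $T=\partial U\in\mathcal Z$ define $\rho(T)=d((U,|T|),\mathcal Q)$. This does not depend on which of the two fillings $U$ is used, and $\rho$ is $\F$-continuous. If $\rho(T)<\delta$, let $\hat s(U)$ be the value of $s$ at any point of $\mathcal Q$ at distance less than $\delta$ from $(U,|T|)$. The function $\hat s$ is well defined and locally constant, and $\hat s(M\setminus U)=-\hat s(U)$. Choosing the filling with $\hat s=1$ gives a continuous section of the double cover. Hence
\begin{equation}\label{trivial}
\overline\lambda\ \text{ vanishes on }\ \{T\in\mathcal Z:\rho(T)<\delta\}.
\end{equation}

Subdivide $X_i$ until the oscillation of $\rho\circ\Phi_i$ on each cell is less than $\delta/2$. Let $Z_i$ be the union of the cells on which $\rho\circ\Phi_i<\delta$, and $Y_i$ the union of the cells on which $\rho\circ\Phi_i>\delta/2$. These are subcomplexes and $X_i=Y_i\cup Z_i$. By \eqref{trivial}, the class $\Phi_i^*\overline\lambda$ vanishes on $Z_i$. Since $\Phi_i^*\overline\lambda^{p+1}\neq0$, the class $\Phi_i^*\overline\lambda^p$ does not vanish on $Y_i$.

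Thus the restrictions $\Phi_i|_{Y_i}$ are $p$-sweepouts. They form an optimal sequence because $\omega_p=\omega_{p+1}$. This sequence is $m$-tight, since its critical set is contained in that of $\{\Phi_i\}$. By Theorem \ref{minmax}(b) there are points $y_i\in Y_i$ such that, along a subsequence, $|\Phi_i(y_i)|\to V\in\mathcal V(\omega,L)$. By ($*$), fillings of $\Phi_i(y_i)$ subconverge to a side of $\spt V$. Hence $\rho(\Phi_i(y_i))\to0$ along a subsequence, which contradicts the definition of $Y_i$.
\end{proof}

\begin{rmk}
The proof needs $k\geq2$ in the claim of Proposition \ref{constant}, and $2k\leq7$ for regularity. We do not know if Theorem A holds in dimensions eight and higher, where a singular point of a minimal hypersurface could transfer middle-dimensional homology from one side to the other.
\end{rmk}

\section{The first widths of open books}

An open book decomposition of $M^{n+1}$ is given by a compact $n$-manifold $P$, the page, and a diffeomorphism $\varphi$ of $P$ that is the identity near $B=\partial P$. The manifold $M$ is obtained from the mapping torus
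$$
(P\times\mathbb R)/\big((x,t+2\pi)\sim(\varphi(x),t)\big)
$$
by collapsing each circle $\{x\}\times\mathbb R/2\pi\mathbb Z$, $x\in B$, to a point. If $r$ is a collar coordinate of $B$ in $P$, then $(r,t)$ are polar coordinates normal to $B$ in $M$.

If $M$ is connected and $B\neq\emptyset$, then $P$ is connected, because $\varphi$ permutes the components transitively and fixes one of them. If $B=\emptyset$, we can make $P$ connected by lifting the fibration to a finite cover of the circle. In that case all references to the collar below should be ignored.

\subsection{The metric}
Let $\varphi$ be the identity on a collar $B\times[0,3]$. Since $n\geq2$, we can choose a metric on $P$ that equals $g_B+dr^2$ on the collar, and whose volume density $\mu$ satisfies
$$
\mu(P)=\pi,\qquad \mu(B\times[0,3])\leq\pi/4.
$$
By Moser's theorem \cite{moser}, after an isotopy supported outside $B\times[0,2]$ we can assume $\varphi^*\mu=\mu$. This does not change $M$.

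Choose a smooth family $\{h_t\}_{t\in\mathbb R}$ of metrics on $P$, equal to $g_B+dr^2$ on $B\times[0,2]$, with $h_{t+2\pi}=\varphi^*h_t$. After multiplying by conformal factors, every $h_t$ has volume density $\mu$.

Given $K\geq2$, let $F$ be a smooth function on $P$, depending only on $r$ in the collar, such that $F=r$ near $B$, $F\geq r$ on $B\times[0,1]$, and $F=K$ on $P'=P\setminus(B\times[0,1])$. Then
$$
g=h_t+F^2dt^2
$$
is a smooth metric on $M$, equal to $g_B+dr^2+r^2dt^2$ near $B$. Its volume element is $F\,d\mu\,dt$. So the unit normal $X=F^{-1}\partial_t$ of the pages is divergence free on $M\setminus B$, and the pages are minimal with area $\pi$. This is the usual way of making the leaves of a foliation minimal \cite{sullivan}.

\begin{lem}\label{page}
If $K$ is sufficiently large, the following holds for every $t$. If $G\subset\Int P$ is open and its boundary $\partial G$ in $\Int P$ is smooth, then
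$$
\int_{\partial G}F\,d\mathcal H^{n-1}_{h_t}\geq\sin\mu(G).
$$
\end{lem}

\begin{proof}
Passing to the complement, we can assume $\mu(G)\leq\pi/2$. It is enough to prove that the integral is at least $\mu(G)$. The set $P'$ is connected and $\mu(P')\geq3\pi/4$. So the relative isoperimetric inequality gives
$$
\mu(G\cap P')\leq C_1\mathcal H^{n-1}(\partial G\cap P'),
$$
with $C_1$ independent of $t$ and $K$.

Let $Y=\eta(r)\,r\partial_r$, where $0\leq\eta\leq1$, $\eta=1$ on $[0,1]$, and $\eta$ is supported in $[0,2)$. Then $Y$ vanishes on $B$, $\Div Y=1$ outside $P'$, and $|\Div Y|\leq C_2$ everywhere. The divergence theorem gives
$$
\mu(G\setminus P')\leq\int_{\partial G\setminus P'}r\,d\mathcal H^{n-1}+2\mathcal H^{n-1}(\partial G\cap P')+C_2\,\mu(G\cap P').
$$
Adding $\mu(G\cap P')$ to both sides, we see that $K\geq2+(C_2+1)C_1$ is sufficient.
\end{proof}

\subsection{The lower bound}
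We fix such a $K$. For $U\in\mathcal C$ let
$$
v_U(t)=\mu(\{x\in P:(x,t)\in U\})\in[0,\pi].
$$
This function is $2\pi$-periodic. Since $1/F$ is integrable on $M$, the map $U\mapsto v_U$ is continuous from $\mathcal C$ to $L^1([0,2\pi])$. The following estimate is a symmetrization inequality of the kind used by Ros \cite{ros} for products.

\begin{prop}\label{symmetrization}
If $\int_0^{2\pi}\cos v_U\,dt=0$, then $\M(\partial U)\geq2\pi$.
\end{prop}

\begin{proof}
We first show that, for any $U\in\mathcal C$ and any smooth $2\pi$-periodic functions $a,b$ with $b\geq0$ and $a^2+b^2\leq1$,
\begin{equation}\label{dual}
\M(\partial U)\geq\int_0^{2\pi}\big(a'v_U+b\sin v_U\big)\,dt.
\end{equation}
By approximation we can assume that $U$ has smooth boundary, with outward unit normal $\nu$. On $\partial U\setminus B$,
$$
1\geq a(t)\langle X,\nu\rangle+b(t)\sqrt{1-\langle X,\nu\rangle^2}.
$$
The field $X$ is divergence free and tangent to the tubes $\{r=\varepsilon\}$. Hence
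$$
\int_{\partial U}a\langle X,\nu\rangle=\int_U\frac{a'}{F}=\int_0^{2\pi}a'v_U\,dt.
$$
The gradient of $t$ along $\partial U$ has norm $F^{-1}\sqrt{1-\langle X,\nu\rangle^2}$. By the coarea formula, Sard's theorem and Lemma \ref{page},
$$
\int_{\partial U}b\sqrt{1-\langle X,\nu\rangle^2}=\int_0^{2\pi}b(\tau)\int_{\partial U\cap\{t=\tau\}}F\,d\mathcal H^{n-1}\,d\tau\geq\int_0^{2\pi}b\sin v_U\,dt.
$$
This proves \eqref{dual}.

Write $v=v_U$, and let the subscript $\varepsilon$ denote convolution with a nonnegative even mollifier. We apply \eqref{dual} to $(a_\varepsilon,b_\varepsilon)$. Since $(\sin v)_\varepsilon-\sin v_\varepsilon\to0$ in $L^1$, taking the supremum over $(a,b)$ gives
$$
\int_0^{2\pi}\sqrt{(v_\varepsilon')^2+\sin^2v_\varepsilon}\,dt\leq\M(\partial U)+o(1).
$$
After an arbitrarily small change we can assume $0<v_\varepsilon<\pi$. The left hand side is then the length of the simple closed curve in the unit two-sphere with colatitude $v_\varepsilon(t)$ at longitude $t$. This curve encloses the area
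$$
\int_0^{2\pi}(1-\cos v_\varepsilon)\,dt=2\pi+o(1).
$$
By the isoperimetric inequality on the sphere its length is at least $2\pi-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The functional $\mathcal I(U)=\int_0^{2\pi}\cos v_U\,dt$ is continuous, and it is odd because $v_{M\setminus U}=\pi-v_U$. So $\omega_1(M,g)\geq2\pi$ by \eqref{odd} and Proposition \ref{symmetrization}.

The map
$$
[a_0:a_1:a_2]\in\RP^2\mapsto\partial\{a_0+a_1\cos t+a_2\sin t<0\}
$$
is continuous in the flat topology. Each of its values is zero or a sum of two pages. So it has no concentration of mass, and its masses are at most $2\pi$. It pulls the double cover $\mathcal C\to\mathcal Z$ back to $S^2\to\RP^2$, and hence it is a two-sweepout. Therefore $\omega_2(M,g)\leq2\pi$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Closed orientable manifolds of odd dimension at least three, and closed simply connected six-manifolds, have open book decompositions (Alexander \cite{alexander}, Lawson \cite{lawson}, Quinn \cite{quinn}). So (i) follows from Theorem B.

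In (ii), the condition $\sigma(M)=0$ is necessary by Theorem A. Suppose that it holds. By Freedman's theorem \cite{freedman} and the classification of indefinite unimodular forms, $M$ is homeomorphic to $S^4$ or to a connected sum of $S^2$-bundles over $S^2$. The sphere is an open book. An $S^2$-bundle over $S^2$ is an open book whose pages are the preimages of the meridians. Connected sums of open books with nonempty bindings are open books. So Theorem B applies.
\end{proof}

\begin{rmk}
We do not know if every smooth structure on a simply connected four-manifold of signature zero has a metric with a multiple width. By Theorem B, one that does not would have no open book decomposition.
\end{rmk}

\section{The first widths of projective spaces}

Let $a+b=n$. The tube of radius $r\in(0,\pi/2)$ around a linear $\RP^b\subset\RP^{n+1}$ has volume $\Theta_{a,b}(r)\,{\rm vol}(\RP^{n+1})$ and perimeter $f_{a,b}(r)\,{\rm vol}(\RP^{n+1})$. Here $f_{a,b}$ is the probability density on $[0,\pi/2]$ proportional to $\sin^ar\cos^br$, and $\Theta_{a,b}(r)=\int_0^rf_{a,b}$. Note that
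$$
f_{1,1}(\pi/4)=1,\quad f_{3,3}(\pi/4)=3/2,\quad {\rm vol}(\RP^3)=\pi^2,\quad{\rm vol}(\RP^7)=\pi^4/6.
$$

\begin{prop}\label{lower}
We have $\omega_1(\RP^3)\geq\pi^2$, $\omega_1(\RP^7)\geq\pi^4/4$ and $\omega_1(\CP^3)\geq\pi^3/4$.
\end{prop}

\begin{proof}
By \eqref{odd} it is enough to bound the perimeter of sets of half the total volume. Viana \cite{viana} proved that the isoperimetric regions of $\RP^{n+1}$ are tubes around linear subspaces (Ritor\'e and Ros \cite{rr} for $n+1=3$). Complements of tubes are tubes, so we can assume $a\leq b$. If $a=b$ the half-volume radius is $\pi/4$, and we get the stated values for $\RP^3$ and $\RP^7$.

Suppose $a<b$. The function $f_{a,b}$ is log-concave. So if the half-volume radius lies in $[r_0,r_1]$, the value of $f_{a,b}$ there is at least the smaller of its values at $r_0$ and $r_1$. Direct evaluation gives, to three decimals:
$$
\begin{array}{c|c|cc|cc|cc}
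(a,b)&f_{a,b}&r_0&r_1&\Theta(r_0)&\Theta(r_1)&f(r_0)&f(r_1)\\ \hline
(0,2)&\frac4\pi\cos^2r&0&0.45&0&0.536&1.273&1.032\\
(0,6)&\frac{32}{5\pi}\cos^6r&0&0.30&0&0.560&2.037&1.549\\
(1,5)&6\sin r\cos^5r&0.46&0.48&0.482&0.513&1.539&1.521\\
(2,4)&\frac{32}\pi\sin^2r\cos^4r&0.63&0.64&0.492&0.507&1.507&1.504
\end{array}
$$
The values of $f$ exceed $1$ in the first row and $3/2$ in the others. This proves the bounds for $\RP^3$ and $\RP^7$.

The Riemannian submersion $\RP^7\to\CP^3$ has fibers of length $\pi$. Taking preimages preserves the half-volume condition and multiplies perimeters by $\pi$. This gives the bound for $\CP^3$.
\end{proof}

Let $M^{n+1}$ be one of the three spaces, written as the space of lines in $\mathbb R^4$, $\mathbb C^4$ or $\mathbb R^8$. Let $G$ be the Grassmannian of subspaces of half dimension, that is $G_2(\mathbb R^4)$, $G_2(\mathbb C^4)$ or $G_4(\mathbb R^8)$. The involution $W\mapsto W^\perp$ acts freely on $G$. Let $Y$ be the quotient, and $\xi\in H^1(Y;\mathbb Z_2)$ the class of the double cover $G\to Y$.

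\begin{lem}\label{height}
In all three cases $\xi^{n+1}\neq0$.
\end{lem}

\begin{proof}
The self-dual and anti-self-dual parts of a simple two-vector identify $G_2(\mathbb R^4)$ with $(S^2\times S^2)/\pm$, and the involution with $(x,y)\mapsto(x,-y)$. Hence $Y=\RP^2\times\RP^2$, and $\xi=\alpha+\beta$ is the sum of the two generators. So $\xi^3=\alpha^2\beta+\alpha\beta^2\neq0$.

The Pl\"ucker embedding identifies $G_2(\mathbb C^4)$ with the quadric $\{z\cdot z=0\}\subset\CP^5$, and the involution with complex conjugation. This quadric is the Grassmannian of oriented planes in $\mathbb R^6$, and conjugation reverses the orientation. Hence $Y=G_2(\mathbb R^6)$ and $\xi=w_1$. The class $w_1^6$ evaluates on $G_2(\mathbb R^5)\subset Y$ to the degree of the Grassmannian of lines in $\mathbb P^4$, modulo two. That degree is $5$, so $\xi^6\neq0$.

Barali\'c, Blagojevi\'c, Karasev and Vu\v ci\'c \cite{bbkv} proved that, for $G_l(\mathbb R^{2l})$ with $l=2^i(2j+1)$, the first vanishing power of $\xi$ is $\xi^{2^{i+1}}$. For $l=4$ this gives $\xi^7\neq0$.
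\end{proof}

\begin{proof}[Proof of Theorem C]
For $W\in G$ and $s\in[-1,1]$ let
$$
U(W,s)=\{[x]\in M:|x_W|^2-|x_{W^\perp}|^2<s|x|^2\},
$$
where $x_W$ is the orthogonal projection of $x$ on $W$. Up to null sets, $U(W,-1)=\emptyset$, $U(W,1)=M$ and $U(W^\perp,-s)=M\setminus U(W,s)$. So $U$ is a continuous map from the suspension of $G$ to $\mathcal C$, equivariant for the free involution $(W,s)\mapsto(W^\perp,-s)$.

The quotient $X$ of the suspension is the Thom space of the line bundle over $Y$ with first Stiefel--Whitney class $\xi$. We get a flat-continuous map $\Phi=\partial U:X\to\mathcal Z$. It has no concentration of mass, since its values are algebraic hypersurfaces of bounded degree.

The suspension is connected, so $\Phi^*\overline\lambda\neq0$. Therefore $\Phi^*\overline\lambda$ is the Thom class $u$, which generates $H^1(X;\mathbb Z_2)$. Under the Thom isomorphism $u^{n+2}$ corresponds to $\xi^{n+1}$. By Lemma \ref{height}, the map $\Phi$ is an $(n+2)$-sweepout.

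In $\RP^3$ and $\RP^7$ the sets $U(W,s)$ are tubes with $a=b$. Their perimeter is largest at radius $\pi/4$, where it equals $\pi^2$ and $\pi^4/4$ respectively. In $\CP^3$ their preimages in $\RP^7$ are such tubes, so their perimeter is at most $\pi^3/4$. Hence $\omega_{n+2}(M)$ is at most the lower bound for $\omega_1(M)$ given by Proposition \ref{lower}.
\end{proof}

\end{document}
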